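\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
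\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Id}{Id}

\title{Connectedness of instanton moduli spaces under half positive
isotropic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph{Abstract.}
We study the moduli spaces of $\SU(2)$ and $\SO(3)$ instantons over a
closed oriented Riemannian four-manifold with $b_1=0$. We assume that
$\frac{s}{3}-2W^+$ is positive definite, as it is for any
anti-self-dual metric of positive scalar curvature. No symmetry or
complex structure is needed, and the charge is arbitrary. We prove that
every non-empty moduli space is connected, thus extending a theorem of
Taubes for the round sphere. The main step is a codimension estimate
for the jumping loci of an elliptic operator coupled to two connections.

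The same construction shows that the mod $2$ homology of the space of
irreducible instantons injects, in degrees at most two, into that of
the space of all irreducible connections. When the charge is as small
as possible, it injects in all degrees. If $b_2>0$, the moduli space of
$\SU(2)$ instantons of charge one has the integral homology of a point.

\tableofcontents

\section{Introduction}

This paper is about the topology of the moduli space of anti-self-dual
connections, or instantons, on a rank two bundle over a closed,
connected, oriented Riemannian four-manifold $X$. The first question
about such a space is whether it is connected. We answer it, for all
values of the charge, when $b_1(X)=0$ and
\begin{equation}\label{eq:pic}
  \tfrac{s}{3}-2W^+>0 \quad\text{as an endomorphism of }\Lambda^+ .
\end{equation}
Here $s$ is the scalar curvature and $W^+$ is the self-dual Weyl
curvature.

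Condition \eqref{eq:pic} is called \emph{half positive isotropic
curvature} (cf.\ \cite{RS}). It is what the vanishing argument of
Atiyah, Hitchin and Singer \cite{AHS} needs in order to show that all
instantons are unobstructed. It is an open condition, and it holds for
metrics of positive isotropic curvature and for anti-self-dual metrics
of positive scalar curvature. Metrics of the latter kind exist on every
connected sum of copies of $\overline{\CP}{}^2$ \cite{LeB}. Under
\eqref{eq:pic} the local structure of the moduli space is thus well
understood, and gluing theory describes its ends. Neither of these
excludes, for example, a compact component made up of irreducible
connections.

For the round four-sphere, connectedness was proved by Taubes
\cite{T84}, for the groups $\SU(2)$ and $\SU(3)$, using Morse theory for
the Yang--Mills functional. In other cases one can turn to complex
geometry. Instantons on $\overline{\CP}{}^2$, and on its connected sums
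with special metrics, have a holomorphic description due to Buchdahl
\cite{Bu86,Bu93} (see also \cite{BS}). On algebraic surfaces there are
irreducibility theorems, such as that of Walter \cite{Wa} for ruled
surfaces and those of Gieseker--Li \cite{GL} and O'Grady \cite{OG} for
large charge. The conjecture of Atiyah and Jones \cite{AJ}, that the
moduli space approximates the space of all connections as the charge
grows, was also proved by holomorphic methods for the sphere
\cite{BHMM} and for ruled surfaces \cite{HM}. Less is known for general
metrics. Taubes' stability theorem \cite{T89} shows that any two
components are joined after sufficiently many further instantons have
been glued in. Teleman \cite{Te} has shown, for certain moduli spaces
over definite manifolds, that the reducible connections lie in a single
component. We know of no earlier result which gives connectedness for
all anti-self-dual metrics of positive scalar curvature with $b_1=0$,
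even in charge one.

Our method adapts an argument of Mukai \cite{Mu} for sheaves on K3
surfaces, which was developed further by Ellingsrud--Str\o mme
\cite{ES}, Beauville \cite{Be} and Kaledin--Lehn--Sorger \cite{KLS}.
There the diagonal of a compact moduli space is detected as the locus
where the space of homomorphisms between two objects jumps. Two things
are needed to make this work for instantons. The first is a substitute
for the complex structure. We use the real rank four bundle of
quaternionic homomorphisms between two instantons, for which the
diagonal has exactly the expected real codimension. The second is a
substitute for compactness. When one of the two connections loses a
unit of charge by bubbling, its moduli space loses eight dimensions,
whereas the codimension of the jumping locus drops by only four. Generic
families with at most three parameters therefore never meet the
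boundary. Jumping loci of coupled Dirac operators have been used for
other purposes by Atiyah--Jones \cite{AJ} and Pidstrigach--Tyurin
\cite{PT}.

The contents of the paper and its main results are as follows.

In Section \ref{sec:instantons} we fix a line bundle $L$ and introduce
the moduli space $\cM_k$ of instantons with determinant $L$ and charge
$k=c_2-\frac14c_1^2$. The irreducible instantons form a subspace
$\cM_k^*$ of the space $\cB_k^*$ of gauge equivalence classes of
irreducible connections. In Section \ref{sec:vanishing} we collect the
consequences of \eqref{eq:pic}. The intersection form of $X$ is negative
definite and diagonal, and we denote by $m$ the number of odd
coordinates of $c_1(L)$ in a diagonal basis. Then $k\in\frac m4+\Z$. The
case of $\SU(2)$ is that in which $L$ is trivial, so that $m=0$. In
Section \ref{sec:jumping} we define the jumping loci, compute their
codimensions and study their behaviour under bubbling.

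These results are put together in Section \ref{sec:main}. Assuming
\eqref{eq:pic} and $b_1(X)=0$, we obtain the following.

\begin{theorem*}[Theorem \ref{thm:connected}]
The moduli space $\cM_k$ is non-empty if and only if $k\geq m/4$, and it
is then connected. If in addition $k\geq 1/2$, then $\cM_k^*$ is a
connected manifold of dimension $8k-3$, dense in $\cM_k$.
\end{theorem*}

The existence statement follows from standard index and gluing
arguments. The new assertion is connectedness.

\begin{theorem*}[Theorem \ref{thm:homology}]
Take coefficients in $\Z/2$.
\begin{itemize}
\item[$(1)$] The map $H_j(\cM_k^*)\to H_j(\cB_k^*)$ is injective for
$j\leq 2$.
\item[$(2)$] If $k=m/4$, it is injective for all $j$.
\item[$(3)$] For all $k$ and $j$, every class in the image of
$H^j_c(\cM_k^*)\to H^j(\cM_k^*)$ is the restriction of a class on
$\cB_k^*$.
\end{itemize}
\end{theorem*}

\begin{theorem*}[Theorem \ref{thm:integral}]
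Let $L$ be trivial and $b_2(X)>0$. Then $H_1(\cM_k^*;\Z)=0$ for all
$k\geq1$, and $\cM_1$ has the integral homology of a point.
\end{theorem*}

Since instantons depend only on the conformal class of the metric, it
is enough that \eqref{eq:pic} hold for one metric in that class. The
restrictions to rank two and to $b_1=0$ are essential to our method
(see Remarks \ref{rem:rank} and \ref{rem:b1}). We do not prove the
Atiyah--Jones conjecture for these manifolds: what we obtain is its
injectivity statement in low degrees, for every charge.

\section{Instantons on four-manifolds}\label{sec:instantons}

Throughout the paper $X$ is closed, connected and oriented, has
$b_1(X)=0$, and carries a metric satisfying \eqref{eq:pic}.

\subsection{Definitions and basic facts}

Fix a hermitian line bundle $L$ with a smooth unitary connection. A
hermitian bundle $E$ of rank two, together with an identification
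$\det E=L$, is determined by its \emph{charge}
$k=c_2(E)-\frac14c_1(L)^2$. We denote it by $E_k$. Let $\cA_k$ be the
space of unitary connections on $E_k$ of Sobolev class $L^2_5$ which
induce the given connection on $L$. Let $\cG_k$ be the group of unitary
automorphisms of determinant one and class $L^2_6$. Note that
$L^2_5\subset C^2$.

The stabilizer $\Gamma_A\subset\cG_k$ of a connection $A$ is $\{\pm1\}$,
$\U(1)$ or $\SU(2)$. We call $A$ \emph{irreducible} in the first case and
\emph{reducible} otherwise. The irreducible connections form a weakly
contractible open set $\cA_k^*$, and $\cB_k^*=\cA_k^*/\cG_k$ is a
connected separable Hilbert manifold.

\begin{definition}
A connection $A\in\cA_k$ is an \emph{instanton} if the trace-free part
$F_A^0$ of its curvature is anti-self-dual. We write $\cM_k$ for the
space of instantons modulo $\cG_k$, and $\cM_k^*=\cM_k\cap\cB_k^*$.
\end{definition}

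For an instanton $A$, let $H^1_A\subset\Omega^1(\su(E_k))$ be the kernel
of $d_A^*\oplus d_A^+$, and let $H^2_A\subset\Omega^+(\su(E_k))$ be the
kernel of $d_A^*$. We shall use the following standard results, for
which we refer to \cite[\S\S 4.2, 4.4, 7.2, 8.2]{DK}. The second is due
to Uhlenbeck and the third goes back to Taubes \cite{T82}.

\begin{proposition}\label{prop:standard}
\begin{itemize}
\item[$(1)$] If $H^2_A=0$, then a neighbourhood of $[A]$ in $\cM_k$ is
homeomorphic to a neighbourhood of the origin in $H^1_A/\Gamma_A$,
compatibly with stabilizers. If $A$ is also irreducible, then near $[A]$
the space $\cM_k^*$ is a submanifold of $\cB_k^*$ with tangent space
$H^1_A$.
\item[$(2)$] Let $B_i$ be instantons of charge $k$. After passing to a
subsequence, there are an integer $l\geq0$, an instanton $B$ of charge
$k-l$, a finite set $Z\subset X$, and unitary isomorphisms
$g_i\colon E_{k-l}\to E_k$ of determinant one over $X\setminus Z$, such
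that $g_i^*B_i\to B$ smoothly on compact subsets of $X\setminus Z$. If
$l=0$ one can take $Z=\emptyset$.
\item[$(3)$] If $\cM_k$ contains a point $[A]$ with $H^2_A=0$, then
$\cM_{k+1}$ is non-empty.
\end{itemize}
\end{proposition}

\subsection{The bundle of quaternionic homomorphisms}

Let $A\in\cA_k$ and $B\in\cA_{k'}$. We define
$$
  V(B,A)\subset\Hom_\C(E_{k'},E_k)
$$
to be the set of real multiples of unitary maps of determinant one.
Since $\R\cdot\SU(2)=\HH$, this is a real subbundle of rank four, whose
complexification is $\Hom_\C(E_{k'},E_k)$. As $A$ and $B$ induce the same
connection on $L$, they define a metric connection on $V(B,A)$, with
curvature
\begin{equation}\label{eq:curvature}
  v\longmapsto F_A^0\,v-v\,F_B^0 .
\end{equation}
The Chern character of the complexification is $4-2(k+k')$, where the
second term has degree four. Hence
\begin{equation}\label{eq:p1}
  p_1(V(B,A))=-2(k+k').
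\end{equation}

The bundle $\mathcal{H}=V(A,A)=\R\oplus\su(E_k)$ is a bundle of
quaternion algebras. It acts on $V(B,A)$ by composition on the left, and
\begin{equation}\label{eq:transitive}
  \mathcal{H}_x\,v=V(B,A)_x\qquad\text{for every }0\neq v\in V(B,A)_x .
\end{equation}
A non-zero parallel section of $V(B,A)$ is a constant multiple of a
unitary isomorphism of determinant one taking $B$ to $A$. Thus such a
section exists if and only if $k'=k$ and $[B]=[A]$.

\section{Consequences of the curvature condition}\label{sec:vanishing}

\subsection{The vanishing theorem}

Let $V$ be a Euclidean vector bundle with a metric connection $\nabla$ of
curvature $F$. We consider the operator
$$
  T_V\colon\Omega^0(V)\oplus\Omega^+(V)\to\Omega^1(V),\qquad
  T_V(u,\chi)=d_\nabla u+\sqrt2\,d_\nabla^*\chi .
$$
Its adjoint is $d_\nabla^*\oplus\sqrt2\,d_\nabla^+$. The factor $\sqrt2$
makes it an operator of Dirac type. By the index theorem (cf.\
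\cite{AHS}),
\begin{equation}\label{eq:index}
  \ind T_V=2p_1(V)+(1-b_1+b^+)\rk V .
\end{equation}
The following is the vanishing argument of \cite{AHS}.

\begin{proposition}\label{prop:vanishing}
There is a constant $C$, independent of the connection, such that
\begin{equation}\label{eq:estimate}
  \norm{\nabla\psi}_{L^2}^2\leq\norm{T_V\psi}_{L^2}^2
  +C\sup|F^+|\,\norm{\psi}_{L^2}^2
\end{equation}
for all $\psi=(u,\chi)$. If $F^+=0$, then $\ker T_V$ consists of the
pairs $(u,0)$ with $u$ parallel.
\end{proposition}

\begin{proof}
We have
$$
  \norm{T_V\psi}^2=\norm{\nabla u}^2+2\norm{d_\nabla^*\chi}^2
  +2\sqrt2\,\langle F^+u,\chi\rangle .
$$
The Weitzenb\"ock formula on self-dual forms \cite[Chapter 6]{FU} reads
$$
  2d_\nabla^+d_\nabla^*\chi=\nabla^*\nabla\chi
  +(\tfrac s3-2W^+)\chi+F^+\cdot\chi ,
$$
where the last term is a universal bilinear expression. Therefore
$$
  \Bigl|\,\norm{T_V\psi}^2-\norm{\nabla\psi}^2
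  -\langle(\tfrac s3-2W^+)\chi,\chi\rangle\Bigr|
  \leq C\sup|F^+|\,\norm{\psi}^2 .
$$
Both statements now follow from \eqref{eq:pic}.
\end{proof}

\begin{corollary}\label{cor:topology}
We have $b^+(X)=0$ and $H_1(X;\Z)=0$.
\end{corollary}

\begin{proof}
Taking $V=\R$ shows that there are no non-zero self-dual harmonic forms.
If $V$ is flat, \eqref{eq:index} then gives $\dim\ker T_V\geq\rk V$, so
$V$ is trivialized by parallel sections. In particular the finite group
$H_1(X;\Z)$ has no non-trivial homomorphism to $\SO(2)$.
\end{proof}

\begin{remark}
It follows that $H^2(X;\Z)$ is torsion free, that it surjects onto
$H^2(X;\Z/2)$, and that $H^1(X;\Z/2)=0$. Hence every $\SO(3)$-bundle on
$X$ is of the form $\su(E_k)$ for some $L$ and $k$, and its automorphisms
lift to $\cG_k$. The spaces $\cM_k$ therefore include all moduli spaces
of $\SO(3)$ instantons.
\end{remark}

We write $T_{B,A}$ for the operator associated with $V(B,A)$.

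\begin{corollary}\label{cor:pairs}
Let $A\in\cA_k$ and $B\in\cA_{k'}$.
\begin{itemize}
\item[$(1)$] $\ind T_{B,A}=4-4(k+k')$.
\item[$(2)$] If $A$ and $B$ are instantons which are not gauge
equivalent, then $\ker T_{B,A}=0$. If $A$ is an irreducible instanton,
then $\ker T_{A,A}$ is spanned by $(\Id,0)$.
\item[$(3)$] If $A$ is an instanton, then $H^2_A=0$ and
$\dim H^1_A=8k-3+\dim\Gamma_A$.
\end{itemize}
\end{corollary}

\begin{proof}
(1) follows from \eqref{eq:p1} and \eqref{eq:index}. By
\eqref{eq:curvature}, the connection on $V(B,A)$ is anti-self-dual when
$A$ and $B$ are instantons, so (2) follows from Proposition
\ref{prop:vanishing}. For (3), apply the same proposition and
\eqref{eq:index} to $\su(E_k)$, which has $p_1=-4k$.
\end{proof}

In particular $\cM_k^*$ is a smooth manifold of dimension $8k-3$, and it
is empty if $k<1/2$.

\subsection{Reducible instantons}

By Donaldson's theorem \cite{Do}, a definite intersection form of a
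closed oriented smooth four-manifold is diagonal over $\Z$. Thus
$H^2(X;\Z)$ has a basis $e_1,\dots,e_n$ with
$e_i\cdot e_j=-\delta_{ij}$. We number it so that
$$
  c_1(L)\equiv e_1+\dots+e_m \pmod 2 .
$$
The possible charges are then the numbers $k\in\frac m4+\Z$.

\begin{proposition}\label{prop:reducible}
The reducible points of $\cM_k$ correspond bijectively to the pairs
$\pm e$ of integral classes with $e\equiv c_1(L)$ mod $2$ and $e^2=-4k$.
In particular they are finite in number. Their stabilizer is $\SU(2)$ if
$k=0$ and $\U(1)$ if $k>0$. If $k\geq1/2$, they lie in the closure of
$\cM_k^*$.
\end{proposition}

\begin{proof}
A reducible connection preserves a splitting $E_k=L_1\oplus L_2$ with
$L_2=L\otimes L_1^{-1}$. The class $e=c_1(L_1)-c_1(L_2)$ has the stated
properties, and it determines $L_1$. The connection is an instanton if
and only if the curvature of $L_1\otimes L_2^{-1}$ is anti-self-dual.
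Since $b^+=0$, this means that the curvature is harmonic. There is such a
connection on $L_1$, and it is unique up to gauge equivalence because
$b_1=0$. The stabilizer is $\SU(2)$ precisely when
$L_1\otimes L_2^{-1}$ is trivial, that is, when $e=0$. Otherwise the
splitting is unique up to order.

Let $k\geq1/2$. We have $\su(E_k)=\R\oplus(L_1\otimes L_2^{-1})$, and the
first summand does not contribute to $H^1_A$. Hence $\U(1)$ acts with
weight two on $H^1_A$, which has real dimension $8k-2>0$. The last
statement follows from Proposition \ref{prop:standard}(1).
\end{proof}

\subsection{The bound on the charge}

\begin{proposition}\label{prop:bound}
The space $\cM_k$ is non-empty if and only if $k\geq m/4$.
\end{proposition}

\begin{proof}
The class $e=e_1+\dots+e_m$ gives a point of $\cM_{m/4}$. Existence for
larger $k$ follows from Proposition \ref{prop:standard}(3) and Corollary
\ref{cor:pairs}(3).

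Conversely, let $A$ be an instanton of charge $k$. Put
$c=e_{m+1}+\dots+e_n$. The class $c-c_1(L)$ is characteristic, so it is
the first Chern class of the determinant line bundle $L'$ of a
spin$^c$ structure. Choose a connection on $L'$ such that $L\otimes L'$
has harmonic, and hence anti-self-dual, curvature. Let $D$ be the Dirac
operator on positive spinors coupled to $A$. Its twisting curvature is
$F_A^0+\frac12F_{L\otimes L'}$, which is anti-self-dual. Therefore
$D^*D=\nabla^*\nabla+s/4$. Taking the trace of \eqref{eq:pic} gives
$s>0$, so $D$ is injective and
$$
  0\geq\ind D=\frac{c^2-\operatorname{sign}(X)}{4}-k=\frac m4-k .
  \qedhere
$$
\end{proof}

\section{Jumping loci}\label{sec:jumping}

In this section the charge $k\geq\max\{m/4,1/2\}$ is fixed. We compare
instantons $B$ of charge at most $k$ with an arbitrary irreducible
connection $A$ of charge $k$.

\subsection{Definitions}

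In order to achieve transversality we allow terms of order zero. Let
$\cK$ be the space of $L^2_5$ sections of
$$
  \Hom_\R(\Lambda^0\oplus\Lambda^+,\Lambda^1)\otimes_\R\mathcal{H}.
$$
Through the action of $\mathcal{H}$ on $V(B,A)$, an element
$\theta\in\cK$ defines an operator
$$
  T_{B,A}+\theta\colon
  L^2_1\bigl((\Lambda^0\oplus\Lambda^+)\otimes V(B,A)\bigr)\to
  L^2\bigl(\Lambda^1\otimes V(B,A)\bigr).
$$
The same $\theta$ acts for every $B$, whatever its charge, and it
commutes with gauge transformations of $B$. Our parameter space is
$$
  \cQ=(\cA_k^*\times\cK)/\cG_k .
$$
This is a vector bundle over $\cB_k^*$, and we regard $\cM_k^*$ as a
subset of its zero section.

\begin{definition}
A \emph{stratum of charge $k'$}, where $k'\leq k$, is either the manifold
$\cM_{k'}^*$ or a single reducible point of $\cM_{k'}$. The non-empty
strata other than $\cM_k^*$ are called \emph{boundary strata}. The
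\emph{jumping locus} of a stratum $S$ of charge $k'$ is
$$
  \cZ_S=\bigl\{(A,\theta,B,\psi)\ \big|\ [B]\in S,\
  \norm{\psi}_{L^2}=1,\ (T_{B,A}+\theta)\psi=0\bigr\}
  \big/(\cG_k\times\cG_{k'}),
$$
where $(A,\theta)\in\cA_k^*\times\cK$. We denote by
$\pi_S\colon\cZ_S\to\cQ$ the projection.
\end{definition}

There are finitely many boundary strata, by Propositions
\ref{prop:reducible} and \ref{prop:bound}. We let $\Sigma\subset\cQ$ be
the union of the images of their jumping loci, and put
$\cU=\cQ\setminus\Sigma$. For $S=\cM_k^*$ we drop the subscript, and write
$$
  \cQ\xleftarrow{\ \pi\ }\cZ\xrightarrow{\ \rho\ }\cM_k^*
$$
for the maps given by $[A,\theta]$ and $[B]$ respectively.

\subsection{Codimension estimates}

\begin{proposition}\label{prop:fredholm}
Let $S$ be a stratum of charge $k'$ whose points have stabilizer
$\Gamma$. Then $\cZ_S$ is a smooth separable Hilbert manifold, and
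$\pi_S$ is a smooth Fredholm map of index
\begin{equation}\label{eq:fredholm}
  \dim S+3-4(k+k')-\dim\Gamma .
\end{equation}
\end{proposition}

\begin{proof}
The statement is local. Let $A$ vary in a slice for the action of
$\cG_k$, and let $B$ vary in a smooth family of instantons representing a
chart of $S$. Over these charts, $\cZ_S$ is the quotient by $\Gamma$ of
the zero set of the smooth map
$$
  \Phi(A,\theta,B,\psi)=(T_{B,A}+\theta)\psi,\qquad
  \norm{\psi}_{L^2}=1 .
$$
The compact group $\Gamma$ acts on $V(B,A)$ by right multiplication by
unit quaternions, so it acts freely on this zero set.

We claim that $d\Phi$ is surjective at each zero. Since $\psi$ lies in
the kernel of $T_{B,A}+\theta$, the variations of $\psi$ tangent to the
unit sphere give the whole image of this operator. Hence the image of
$d\Phi$ is closed, and any $\eta$ orthogonal to it satisfies
$(T_{B,A}+\theta)^*\eta=0$. By elliptic regularity, $\psi$ and $\eta$ are
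of class $C^2$. Varying $\theta$, we also get
$\int_X\langle\dot\theta\psi,\eta\rangle=0$ for all $\dot\theta\in\cK$.
As $\dot\theta$ can be multiplied by any smooth function, the integrand
vanishes pointwise.

Let $x$ be a point with $\psi(x)\neq0$. Write
$\psi(x)=\sum_{a=1}^4\omega_a\otimes v_a$, where the $\omega_a$ are a
basis of $(\Lambda^0\oplus\Lambda^+)_x$ and $v_1\neq0$. Given
$\xi\in\Lambda^1_x$ and $h\in\mathcal{H}_x$, take
$\dot\theta(x)=f\otimes h$, where $f(\omega_1)=\xi$ and $f(\omega_a)=0$
for $a>1$. Then $(\dot\theta\psi)(x)=\xi\otimes hv_1$. By
\eqref{eq:transitive} these vectors span the fibre, so $\eta(x)=0$. Thus
$\eta$ vanishes on a non-empty open set. Applying $T_{B,A}$ to the
equation for $\eta$ gives an inequality
$|\nabla^*\nabla\eta|\leq C(|\eta|+|\nabla\eta|)$. By Aronszajn's theorem
\cite{Ar}, a solution of such an inequality on a connected manifold
which vanishes on an open set is zero. This proves the claim.

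The zero set of $\Phi$ is therefore a manifold. The derivative of its
projection to the variables $(A,\theta)$ has the same kernel and cokernel
as the partial derivative of $\Phi$ in the variables $(B,\psi)$. The
latter is Fredholm, of index $\dim S+\ind T_{B,A}-1$. Dividing by $\Gamma$
and using Corollary \ref{cor:pairs}(1), we obtain \eqref{eq:fredholm}.
\end{proof}

\begin{corollary}\label{cor:codim}
The map $\pi$ has index zero. For every boundary stratum $S$, the index
of $\pi_S$ is at most $-c(k)$, where
$$
  c(k)=\begin{cases}4&\text{if }k>m/4,\\ 8k-2&\text{if }k=m/4.\end{cases}
$$
In particular $c(k)\geq2$.
\end{corollary}

\begin{proof}
Write $k'=k-l$. If $S=\cM_{k'}^*$, then $\dim S=8k'-3$ and
\eqref{eq:fredholm} equals $-4l$. If $S$ is a point with stabilizer
$\SU(2)$, then $k'=0$ and the index is again $-4l$. If $S$ is a point
with stabilizer $\U(1)$, then $k'\geq1/4$ and the index is
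$-4l-(8k'-2)\leq-4l$.

Thus the boundary strata with $l\geq1$ have index at most $-4$, and those
with $l=0$ have index $-(8k-2)$. If $k=m/4$ only the latter occur, by
Proposition \ref{prop:bound}. If $k>m/4$, then $k\geq1$ and $8k-2>4$.
\end{proof}

\subsection{Behaviour under bubbling}

The estimate \eqref{eq:estimate} does not involve the anti-self-dual part
of the curvature. For this reason an element of the kernel cannot be lost
in a bubble.

\begin{lemma}\label{lem:limit}
Let $(A_i,\theta_i)\to(A,\theta)$ in $\cA_k\times\cK$. Let $B_i$ be
instantons of a fixed charge which converge to $B$ as in Proposition
\ref{prop:standard}$(2)$. If $T_{B_i,A_i}+\theta_i$ has non-zero kernel
for all $i$, then so does $T_{B,A}+\theta$.
\end{lemma}

\begin{proof}
Choose $\psi_i$ in the kernel with $\norm{\psi_i}_{L^2}=1$. By
\eqref{eq:curvature}, the self-dual curvature of $V(B_i,A_i)$ comes from
$A_i$ alone, and so it is uniformly bounded. The $\theta_i$ are also
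uniformly bounded. Hence \eqref{eq:estimate} bounds
$\norm{\nabla\psi_i}_{L^2}$. By Kato's inequality the functions
$|\psi_i|$ are bounded in $L^2_1(X)$, and therefore in $L^4(X)$. If
$Z_\epsilon$ denotes the $\epsilon$-neighbourhood of the finite set $Z$,
H\"older's inequality gives
\begin{equation}\label{eq:noloss}
  \int_{Z_\epsilon}|\psi_i|^2\leq C\epsilon^2 ,
\end{equation}
with $C$ independent of $i$ and $\epsilon$.

Use the $g_i$ to regard the $\psi_i$ as forms with values in $V(B,A)$
over $X\setminus Z$. This does not change the action of $\theta_i$. The
$\psi_i$ are then bounded in $L^2_1$ on compact sets. A subsequence
converges on compact sets, weakly in $L^2_1$ and strongly in $L^2$, to a
solution $\psi$ of $(T_{B,A}+\theta)\psi=0$ on $X\setminus Z$. By
\eqref{eq:noloss} we have $\norm{\psi}_{L^2}=1$.

It remains to extend the equation across $Z$. Let $\beta_\epsilon$ be a
cut-off function which vanishes on $Z_\epsilon$, equals one outside
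$Z_{2\epsilon}$, and has $|d\beta_\epsilon|\leq C/\epsilon$. Then
$\norm{d\beta_\epsilon}_{L^2}=O(\epsilon)$. For any smooth $\eta$,
$$
  0=\langle\psi,(T_{B,A}+\theta)^*(\beta_\epsilon\eta)\rangle
  \longrightarrow\langle\psi,(T_{B,A}+\theta)^*\eta\rangle
  \qquad\text{as }\epsilon\to0 .
$$
So $\psi$ is a weak solution on $X$, and it lies in $L^2_1$ by elliptic
regularity.
\end{proof}

\begin{proposition}\label{prop:proper}
\begin{itemize}
\item[$(1)$] The map $(\pi,\rho)\colon\cZ\to\cQ\times\cM_k^*$ is proper.
\item[$(2)$] The set $\cU$ is open, and $\pi\colon\pi^{-1}(\cU)\to\cU$ is
proper.
\end{itemize}
\end{proposition}

\begin{proof}
(1) If $[A_i,\theta_i]$ and $[B_i]$ converge, we can choose convergent
representatives. The operators $T_{B_i,A_i}+\theta_i$ then converge in
norm to an elliptic operator. By the elliptic estimate and Rellich's
lemma, unit vectors in their kernels have a subsequence which converges
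in $L^2_1$.

(2) Take a convergent sequence in $\Sigma$, and corresponding instantons
$B_i$, which we may assume to lie in a single boundary stratum. Either
this stratum is a point, or it has charge less than $k$. In both cases
the limit given by Proposition \ref{prop:standard}(2) lies in a boundary
stratum. By Lemma \ref{lem:limit}, $\Sigma$ is closed.

Now take a sequence in $\cZ$ whose image converges to a point of $\cU$.
By Lemma \ref{lem:limit}, the limit $B$ of a subsequence of the $B_i$
cannot lie in a boundary stratum. Hence $B$ is irreducible of charge
$k$, and $[B_i]\to[B]$ in $\cM_k^*$. We conclude by (1).
\end{proof}

\subsection{The fibre over an instanton}

\begin{proposition}\label{prop:diagonal}
Every point $[A]\in\cM_k^*$ lies in $\cU$ and is a regular value of $\pi$.
Its inverse image is a single point, which $\rho$ maps to $[A]$.
\end{proposition}

\begin{proof}
By Corollary \ref{cor:pairs}(2), the only instanton $B$ with
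$\ker T_{B,A}\neq0$ is $A$ itself, up to gauge equivalence. So
$[A]\in\cU$. The unit vectors in $\ker T_{A,A}$ are $\pm\psi$, where
$\psi=(a\Id,0)$ for a constant $a>0$. They are exchanged by $(1,-1)$ in
$\cG_k\times\cG_k$, and so they give a single point of $\cZ$.

An element of the kernel of $d\pi$ at this point is a pair
$(b,\dot\psi)$, with $b\in H^1_A$ and $\dot\psi\perp\psi$, such that
$$
  T_{A,A}\dot\psi-a\,b=0 .
$$
Here we regard $b$ as a one-form with values in
$\su(E_k)\subset\mathcal{H}$. Since $T_{A,A}^*b=0$, the two terms are
orthogonal. Hence $b=0$ and $\dot\psi\in\ker T_{A,A}=\R\psi$, so that
$\dot\psi=0$. Thus $d\pi$ is injective. It has index zero, so it is an
isomorphism.
\end{proof}

\begin{remark}\label{rem:rank}
The index of $\pi$ is zero because the cokernel of $T_{A,A}$, which is
$H^1(X;\R)\oplus H^1_A$, coincides with the tangent space to $\cM_k^*$.
This uses both $b_1=0$ and the identity $\HH=\R\oplus\su(2)$. For
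$\SU(r)$ with $r\geq3$, the real span of the unitary maps of determinant
one is the whole bundle of complex homomorphisms, and the cokernel is
twice as large as the tangent space.
\end{remark}

\section{Connectedness and homology of the moduli spaces}
\label{sec:main}

\subsection{Lifting bordisms}

We use the following form of Smale's transversality theorem (see
\cite{Sm} and \cite[\S4.3]{DK}). Suppose given finitely many smooth
Fredholm maps from separable Hilbert manifolds to $\cQ$. Then a smooth map
from a compact manifold to $\cQ$ can be made transverse to all of them by
an arbitrarily small perturbation. If it is already transverse near the
boundary, it need not be changed there.

\begin{proposition}\label{prop:lifting}
Let $k\geq\max\{m/4,1/2\}$. Let $N$ be a closed $j$-manifold and
$g\colon N\to\cM_k^*$ a smooth map. Suppose that $N$ bounds a compact
manifold $W$ and that $g$ extends to a map $W\to\cB_k^*$. Then $N$ is the
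boundary of a manifold $W'$ such that $g$ extends to a proper map
$W'\to\cM_k^*$. If $j\leq c(k)-2$, we can take $W'$ to be compact.
\end{proposition}

\begin{proof}
Let $f\colon W\to\cQ$ be a smooth extension of $g$. By Proposition
\ref{prop:proper}(2), the regular values of $\pi$ in $\cU$ form an open
subset of $\cQ$. By Proposition \ref{prop:diagonal} it contains
$\cM_k^*$. Hence, near $\partial W$, the map $f$ misses $\Sigma$ and is
transverse to $\pi$. We perturb $f$ away from the boundary so that it
becomes transverse to all the maps $\pi_S$, and we put
$$
  W'=\{(w,z)\in W\times\cZ\mid f(w)=\pi(z)\}.
$$
This is a manifold of dimension $j+1$. By Proposition
\ref{prop:diagonal}, its boundary projects diffeomorphically onto $N$,
and the map $W'\to\cM_k^*$ induced by $\rho$ restricts to $g$. This map is
proper by Proposition \ref{prop:proper}(1).

If $j+1<c(k)$, then by Corollary \ref{cor:codim} the fibre product of $f$
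with $\pi_S$ has negative dimension for each boundary stratum $S$, and is
therefore empty. Thus $f(W)\subset\cU$, and $W'$ is compact by
Proposition \ref{prop:proper}(2).
\end{proof}

\subsection{Connectedness}

\begin{theorem}\label{thm:connected}
Let $X$ be a closed, connected, oriented Riemannian four-manifold with
$b_1(X)=0$ which satisfies \eqref{eq:pic}. Then $\cM_k$ is non-empty if
and only if $k\geq m/4$, and it is then connected. If in addition
$k\geq1/2$, then $\cM_k^*$ is a connected manifold of dimension $8k-3$,
dense in $\cM_k$.
\end{theorem}

\begin{proof}
The criterion for non-emptiness is Proposition \ref{prop:bound}. Assume
that $k\geq m/4$.

If $k<1/2$, there are no irreducible instantons, and $(m,k)$ is $(0,0)$
or $(1,1/4)$. In Proposition \ref{prop:reducible} we must then have $e=0$
or $e=\pm e_1$ respectively. So $\cM_k$ is a point.

If $k\geq1/2$, then $\cM_k^*$ is dense by Proposition
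\ref{prop:reducible}, and it is enough to show that it is connected. Any
two of its points are joined by a path in $\cB_k^*$. Since $c(k)\geq2$,
Proposition \ref{prop:lifting} with $j=0$ gives a compact one-manifold
$W'$ with exactly two boundary points, and a map $W'\to\cM_k^*$ which
sends them to the given points. The two boundary points are the ends of
an arc in $W'$, whose image is the required path.
\end{proof}

\begin{remark}\label{rem:b1}
The hypothesis $b_1=0$ cannot simply be omitted. The product metric on
$S^1\times\mathbb{RP}^3$ satisfies \eqref{eq:pic}, and the moduli space
of flat $\SU(2)$ connections on this manifold has two components.
\end{remark}

\subsection{Homology with coefficients in $\Z/2$}

\begin{theorem}\label{thm:homology}
Let $X$ be as in Theorem \ref{thm:connected}, and take coefficients in
$\Z/2$.
\begin{itemize}
\item[$(1)$] The map $H_j(\cM_k^*)\to H_j(\cB_k^*)$ is injective for
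$j\leq2$.
\item[$(2)$] If $k=m/4$, it is injective for all $j$.
\item[$(3)$] For all $k$ and $j$, every class in the image of
$H^j_c(\cM_k^*)\to H^j(\cM_k^*)$ is the restriction of a class on
$\cB_k^*$.
\end{itemize}
\end{theorem}

\begin{proof}
We may assume that $\cM_k^*$ is non-empty. By Thom's theorem \cite{Th},
the unoriented bordism spectrum is a wedge of mod $2$
Eilenberg--MacLane spectra. Hence the natural map from unoriented bordism
to mod $2$ homology has a natural right inverse. It follows that a class
$z\in H_j(\cM_k^*)$ which vanishes in $\cB_k^*$ is represented by a map
$g\colon N\to\cM_k^*$ which bounds in $\cB_k^*$. By Proposition
\ref{prop:lifting}, $z=0$ if $j\leq c(k)-2$.

If $k>m/4$ this proves (1). If $k=m/4$ it gives injectivity for
$j<8k-3$. In that case $\cM_k$ contains a reducible point, so the
connected manifold $\cM_k^*$ is not compact. Its homology therefore
vanishes in degrees $j\geq8k-3$. This proves (2) and the remaining case
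of (1).

For (3), let $u\in H^j_c(\cM_k^*)$, and let $z$ be as above, with $j$
arbitrary. The pull-back of $u$ under the proper map $W'\to\cM_k^*$ has
compact support, and so it evaluates to zero on $\partial W'$. Thus $u$
annihilates the kernel of $H_j(\cM_k^*)\to H_j(\cB_k^*)$. Over a field,
the annihilator of this kernel is the image of $H^j(\cB_k^*)$.
\end{proof}

\subsection{Integral homology and the case of charge one}

We now take $L$ to be trivial, $k\geq1$ and $n=b_2(X)>0$. Donaldson's map
$H_2(X;\Z)\to H^2(\cB_k^*;\Z)$ (see \cite[\S\S5.1, 5.2]{DK}) has an
adjoint, which we denote by
$$
  \mu\colon H_2(\cB_k^*;\Z)\to H^2(X;\Z).
$$
We need the following standard calculation.

\begin{lemma}\label{lem:gauge}
The space $\cB_k^*$ is simply connected. The group $H_2(\cB_k^*;\Z)$ has
a subgroup of index two which $\mu$ maps isomorphically onto a subgroup
of index two in $H^2(X;\Z)$.
\end{lemma}

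\begin{proof}
The classifying space of the based gauge group is a component of the
space of based maps $X\to B\SU(2)$, and all these components are homotopy
equivalent \cite[\S5.1]{DK}. Since $\SU(2)$ is $2$-connected, we get
$\pi_i\cG_k=[S^{i+1}\wedge X,B\SU(2)]$ for $i=0,1$. As $H_1(X;\Z)=0$, the
suspension of $X$ is obtained, up to homotopy, by attaching a five-cell
to a wedge of $n$ three-spheres. The attaching map is essential on each
sphere because $e_i^2$ is odd. The Puppe sequence is
$$
  \pi_4(S^3)^n\to\pi_5(S^3)\to\pi_1\cG_k\to
  \pi_3(S^3)^n\to\pi_4(S^3)\to\pi_0\cG_k\to0 .
$$
The first and fourth maps are given by composition with suspensions of
the Hopf map, and so they are surjections onto $\Z/2$. Hence $\cG_k$ is
connected, and $\pi_1\cG_k$ embeds with index two in
$\pi_3(S^3)^n=H^2(X;\Z)$. This embedding assigns to a loop of gauge
transformations its degrees over surfaces in $X$, and agrees with $\mu$
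up to sign. Finally, $\cB_k^*$ is weakly equivalent to the classifying
space of $\cG_k/\{\pm1\}$. It is therefore simply connected, and
$H_2(\cB_k^*;\Z)=\pi_1(\cG_k/\{\pm1\})$ contains $\pi_1\cG_k$ with index
two.
\end{proof}

\begin{proposition}\label{prop:integral}
The map $H_j(\cM_k^*;\Z)\to H_j(\cB_k^*;\Z)$ is injective for $j\leq2$.
\end{proposition}

\begin{proof}
In these degrees integral homology coincides with oriented bordism. So it
is enough to show that, in Proposition \ref{prop:lifting}, an orientation
of $W$ gives an orientation of $W'$ inducing the same orientation on $N$.

The operators $T_{B,A}+\theta$ are defined for all $A,B\in\cA_k^*$. They
have even index, so the elements $(\pm1,\pm1)$ act trivially on their
determinant lines. These lines therefore form a real line bundle $\delta$
on $\cQ\times\cB_k^*$. Similarly $\det T\cM_k^*$ is the restriction of the
determinant line bundle of $d_B^*\oplus d_B^+$ on $\cB_k^*$. Both bundles
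are trivial, by Lemma \ref{lem:gauge}. The description of $d\pi$ in the
proof of Proposition \ref{prop:fredholm} gives
$$
  \det(d\pi)\cong\rho^*\det T\cM_k^*\otimes(\pi,\rho)^*\delta ,
$$
since the normal line to the unit sphere is trivialized by $\psi$. We can
thus trivialize $\det(d\pi)$, and this orients $W'$. At the points of
$\cZ$ over $\cM_k^*$ the map $d\pi$ is invertible, so the trivialization
amounts to a sign. This sign is constant by Theorem \ref{thm:connected},
and we choose it to be positive. The projection $\partial W'\to N$ then
preserves orientation.
\end{proof}

\begin{theorem}\label{thm:integral}
Let $X$ be as in Theorem \ref{thm:connected}, with $b_2(X)>0$, and let
$L$ be trivial. Then $H_1(\cM_k^*;\Z)=0$ for all $k\geq1$, and $\cM_1$
has the integral homology of a point.
\end{theorem}

\begin{proof}
The first statement follows from Lemma \ref{lem:gauge} and Proposition
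\ref{prop:integral}.

For the second we use Donaldson's description of $\cM_1$ (see \cite{FU}
and \cite[\S\S5.1, 5.3, 8.3]{DK}). It applies because $b^+=0$, all
instantons are unobstructed, and the only flat connection is trivial.
There is a compact oriented five-manifold $Y\subset\cM_1^*$ with boundary
$X\sqcup P_1\sqcup\dots\sqcup P_n$, where $P_i\cong\CP^2$, such that
$\cM_1$ is obtained from $Y$ by attaching an open collar to $X$ and a cone
to each $P_i$. Up to sign, $\mu$ restricts to Poincar\'e duality on
$H_2(X)$, and it sends a generator of $H_2(P_i)$ to $e_i$.

In particular $\mu$ is surjective, and so it is an isomorphism by Lemma
\ref{lem:gauge}. Since $Y$ is a deformation retract of $\cM_1^*$, it is
connected and $H_1(Y)=0$. Moreover, by Proposition \ref{prop:integral},
$\mu$ is injective on $H_2(Y)$. It follows that
$\bigoplus_iH_2(P_i)\to H_2(Y)$ is an isomorphism.

The map $H^2(Y)\to H^2(\partial Y)$ is then injective, and
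$H^1(\partial Y)=0$. Hence $H_3(Y)=H^2(Y,\partial Y)=0$. Also
$H_4(Y,\partial Y)=H^1(Y)=0$, so $H_4(Y)$ is the quotient of
$H_4(\partial Y)$ by $[\partial Y]$. It is thus freely generated by the
classes $[P_i]$. We have shown that $\bigsqcup_iP_i\to Y$ induces an
isomorphism on homology in all positive degrees. By the Mayer--Vietoris
sequence, attaching the cones gives a space with the homology of a point.
\end{proof}

\end{document}
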